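\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Thin systems of isometries]{Thin systems of isometries are exceptional in every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study balanced systems of isometries, i.e.\ finite collections of partial isometries of an interval whose domains have total length equal to that of the interval. We prove that, for every $k\ge3$, the systems of thin type form a null set in the $(3k-3)$-dimensional space of balanced systems of order $k$. In fact, their Hausdorff dimension is at most $(1-c)(3k-3)$, where $c>0$ is an absolute constant. A similar bound holds for symmetric systems of order at least five, and for every fixed choice of the isometries when only their domains vary. The proof counts finite orbits and uses no renormalization.
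\end{abstract}

\maketitle

\section{Introduction and motivation}
\label{intro}

A {\em system of isometries} of order $k$ on $D=[0,1]$ is a collection of isometries $\varphi_i\colon A_i\to B_i$, $i=1,\dots,k$, between closed subintervals of $D$ of positive length, called the {\em bases}. Each $\varphi_i$ may preserve or reverse the orientation. The {\em orbit} of a point consists of all its images under the compositions of the maps $\varphi_i^{\pm1}$ that are defined at it. These systems were introduced by Gaboriau, Levitt and Paulin in their proof of Rips' theorem on free actions on real trees~\cite{GLP}; see also~\cite{BF}.

Suppose that the orbits are dense and that the generators are independent, meaning that no nontrivial reduced word fixes an interval pointwise. Interval exchanges give the obvious examples. Levitt discovered that there are others, which cannot be reduced to interval exchanges, with or without flips~\cite{Le93}. They are said to be of {\em thin type} (or exotic, or of Levitt type), and they appear from order three on. The geometry of their orbits was studied by Gaboriau~\cite{Ga}. Dynnikov used them to construct chaotic plane sections of triply periodic surfaces~\cite{Dy}, the objects at the center of Novikov's problem~\cite{No}.

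A system of thin type satisfies two elementary constraints. The points $0$ and $1$ must be endpoints of bases, and
\begin{equation}
\label{eq:balance}
|A_1|+\dots+|A_k|=1,
\end{equation}
where $|\cdot|$ is the Lebesgue measure~\cite{GLP}. We call a system with these two properties {\em balanced}. The space $\BB_k$ of balanced systems of order $k$ is a finite union of convex polyhedral sets, and has dimension $3k-3$. How large is the set of thin systems inside $\BB_k$? This is the counterpart, for systems of isometries, of the question whether chaotic sections are exceptional in Novikov's problem. We refer to~\cite{Dy,Sk} for the connection.

The answers known to us concern special subfamilies. The best known one leads to the Rauzy gasket, which has measure zero by an argument of Yoccoz (see~\cite{Le93,DD,AS}), and Hausdorff dimension less than two by a theorem of Avila, Hubert and Skripchenko~\cite{AHS}. Another subfamily is formed by the interval translation maps of Boshernitzan and Kornfeld~\cite{BK}. For maps of three intervals, there are measure and dimension estimates~\cite{BT,Vo,AFHS}, and for any number of intervals, topological genericity of the finite type was obtained by Drach, Staresinic and van Strien~\cite{DSS}. The metric results just quoted rest on explicit induction algorithms, for which Fougeron has developed a general theory~\cite{Fo}. None of these families contains an open subset of $\BB_k$ with $k\ge3$.

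In this paper, we answer the question in every order. Let $\EE_k\subset\BB_k$ be the set of balanced systems for which almost every orbit is infinite. It contains all the systems of thin type. We show that there is an absolute constant $c>0$ such that
\[
\dim_H\EE_k\le(1-c)(3k-3)\qquad\text{for every }k\ge3
\]
(Corollary~\ref{co:main}). Thus thin systems form a null set in $\BB_k$, and their codimension grows linearly with $k$. The result is a case of Theorem~\ref{th:main}, which applies to any affine family in which the bases can be enlarged in four independent ways while the isometries stay fixed.

The proof is based on three observations:
\begin{enumerate}
\item shortening the domains of a balanced system by a total amount $\ve$ creates a family of finite orbits of mass at least $\ve$; this is Levitt's inequality for the cost of an equivalence relation~\cite{Le95};
\item lengthening them by $t$ affects finite orbits of mass at most $2t$, and this is too little to remove them all for every way of distributing the length $\ve$ among four endpoints;
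\item finite orbits of mass $\ve$ cannot all be destroyed by a perturbation much smaller than $\ve^2$.
\end{enumerate}
The second one is in the spirit of the classical fact that isolated vertices prevent sparse random graphs from being connected~\cite{ER}.

Here is the plan. Section~\ref{itm} looks at interval translation maps, which show that the restriction $k\ge3$ is needed. Section~\ref{general} sets up the counting of finite orbits. Families with at least four parameters are treated in Section~\ref{four}, and an estimate that is uniform in the number of parameters is obtained in Section~\ref{many}. In Section~\ref{persistency}, we let the isometries vary and complete the proof. Section~\ref{conclu} discusses what the method leaves out.

\section{Interval translation maps}
\label{itm}

Suppose that $A_1,\dots,A_k$ partition $D$ up to endpoints, and that $\varphi_i(x)=x+\tau_i$. The system is balanced, and it defines a map $f\colon D\to D$, the interval translation map of~\cite{BK}. It depends on $k-1$ division points and $k$ translations. A finite orbit of the system contains a periodic point of $f$, which gives a nontrivial integer relation among the $\tau_i$. Hence almost every such system has only infinite orbits, and we obtain the following.

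\begin{proposition}
\label{pr:itm}
We have $\dim_H\EE_k\ge2k-1$ for every $k\ge2$. The set $\EE_2$ has positive measure in $\BB_2$.
\end{proposition}

For $k=2$, write $A_1=[0,\beta]$ and $A_2=[\beta',1]$. Once the translations are fixed, only the two endpoints $\beta$ and $\beta'$ can move, and \eqref{eq:balance} forces them to move together. Every point lost by one domain is gained by the other. We will see that such a perfect compensation cannot occur among four independently moving endpoints, even approximately.

\section{General results}
\label{general}

It is convenient to regard each $\varphi_i$ as an isometry of $\Rr$, and to allow $A_i$ and $B_i$ to stick out of $D$. The {\em graph} of a system $S$ has vertex set $D$, and has an edge $(i,x)$ joining $x$ to $\varphi_i(x)$ whenever $x\in A_i$ and $x,\varphi_i(x)\in D$. Loops and multiple edges are allowed. The orbits of $S$ are the connected components of this graph.

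\subsection{The mass of trees}

Let $D_{\rm fin}$ be the union of the finite orbits. The {\em mass} $\nu$ of a Borel family of finite orbits is the Lebesgue measure of the set of their leftmost points. The set $D_{\rm fin}$ splits into countably many Borel pieces, on each of which the passage to the leftmost point of the orbit is an isometry. Therefore
\begin{equation}
\label{eq:transport}
\int\#(T\cap Y)\,d\nu(T)=|Y\cap D_{\rm fin}|\qquad\text{for every Borel }Y\subset D.
\end{equation}
In particular, the finite orbits that meet $Y$ have mass at most $|Y|$.

By a {\em tree} of $S$ we mean a finite orbit with one edge fewer than it has vertices. Denote by $m(S)$ the mass of all the trees of $S$, and define the {\em deficit} of $S$ by
\[
\sigma(S)=1-\sum_{i=1}^k|A_i|.
\]
We need the following result of Levitt~\cite{Le95}: if $Y\subset D$ is a Borel union of infinite orbits, then
\begin{equation}
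\label{eq:cost}
\sum_{i=1}^k\bigl|\{x\in Y\colon(i,x)\text{ is an edge}\}\bigr|\ge|Y|.
\end{equation}

\begin{lemma}
\label{le:deficit}
Every system satisfies $m(S)\ge\sigma(S)$.
\end{lemma}

\begin{proof}
A finite orbit that is not a tree has at least as many edges as vertices. By~\eqref{eq:transport}, the left-hand side of~\eqref{eq:cost} with $Y=D_{\rm fin}$ is therefore at least $|D_{\rm fin}|-m(S)$. Adding~\eqref{eq:cost} with $Y=D\setminus D_{\rm fin}$, we get $\sum_i|A_i|\ge1-m(S)$.
\end{proof}

\subsection{Monotone families}

\begin{defn}
\label{de:family}
A {\em monotone family} is a family of systems of order $k$ indexed by $(p,u)\in\Rr^d\times\Rr^N$ with the following properties:
\begin{enumerate}
\item $\varphi_i(x)=\pm x+\tau_i(p)$, where the signs are fixed and the $\tau_i$ are affine;
\item each endpoint of each $A_i$ is an affine function of $(p,u)$ that depends on at most one of the coordinates $u_1,\dots,u_N$;
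\item as $u_j$ increases, the endpoints depending on it move outward, with speeds that add up to $1$.
\end{enumerate}
A parameter is {\em proper} if all the intervals $A_i$ have positive length. Only proper parameters define systems.
\end{defn}

Until Section~\ref{persistency}, the family and $p$ are fixed, and we write $m(u)$ and $\sigma(u)$. Let $e_1,\dots,e_N$ be the standard basis of $\Rr^N$. Inequalities between vectors are understood coordinatewise, and $\|\cdot\|$ is the sup norm. By property~(3),
\[
\sigma(u+t)=\sigma(u)-(t_1+\dots+t_N).
\]

Let $b$ be proper, and let $T$ be a tree of $b$. For each $j$, the {\em exit time} $x_j(T)\in[0,\infty]$ is the supremum of the numbers $t\ge0$ such that no edge added in passing from $b$ to $b+te_j$ has an endpoint in $T$.

\begin{lemma}
\label{le:exit}
Let $b$ be proper.
\begin{enumerate}
\item If $t\ge0$, and $t_j<x_j(T)$ whenever $t_j>0$, then $T$ is a tree of $b+t$. Its exit times at $b+t$ are $x_j(T)-t_j$.
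\item For every $y\ge0$, the trees of $b$ with $x_j\le y$ have mass at most $2y$.
\item If $b\le v$, then $m(b)\ge m(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Different coordinates move different endpoints. So the edges added in passing from $b$ to $b+t$ are those added in passing from $b$ to one of the $b+t_je_j$, and (1) follows. The endpoints of the edges added in passing from $b$ to $b+y'e_j$ form a set of measure at most $2y'$. If $y'>y$, then every tree with $x_j\le y$ meets this set. This gives (2) by~\eqref{eq:transport}. Finally, the graph of $b$ is a subgraph of that of $v$. Hence the leftmost point of a tree of $v$ is also the leftmost point of a tree of $b$, which proves (3).
\end{proof}

Denote by $H$ the hyperplane $\{u\in\Rr^N\colon\sigma(u)=0\}$. For $\ell>0$ and $\mu\ge0$, define
\[
F=F(p,\ell,\mu)=\{u\in H\colon\|u\|\le1/\ell,\ \min_i|A_i|\ge\ell,\ m(u)\le\mu\}.
\]
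Our next goal is to cover $F$ efficiently. All cubes are closed and parallel to the axes. The letter $C$ denotes constants that may depend on the family and on $\ell$, but not on $p$, on $\mu$ or on the scale.

\section{Four parameters}
\label{four}

Throughout this section, $N\ge4$ and $\eta=10^{-5}$. The following proposition says that, close to any system with a small positive deficit, there is a system that still has many trees although its deficit is negative.

\begin{proposition}
\label{pr:four}
Let $b$ be proper with $\sigma(b)=\ve>0$. Then there exists $v=b+\sum_{j=1}^4t_je_j$ with $0\le t_j\le2\ve$ such that
\[
\sigma(v)\le-\eta\ve\qquad\text{and}\qquad m(v)\ge\eta^6\ve.
\]
\end{proposition}

\begin{proof}
We measure deficits, masses and exit times in units of $\ve$, so that $\sigma(b)=1$. All sums over $j$ run from $1$ to $4$. Suppose that no such $v$ exists, and set $\delta=1/56$.

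Let $b'$ be one of the four parameters
\[
b,\qquad b+\tfrac17e_2,\qquad b+\tfrac17e_3,\qquad b+\tfrac17e_4.
\]
Put $s=\sigma(b')\in\{1,6/7\}$ and $M=m(b')$. By Lemma~\ref{le:deficit}, $M\ge s$.

Call a tree of $b'$ {\em long} if $\sum_j\min(x_j,1)>s+5\eta$. For a long tree, let $t_j$ be the largest multiple of $\eta$ strictly below $\min(x_j,1)$, or $t_j=0$ if $x_j=0$. Then $\sum_jt_j\ge s+\eta$. By Lemma~\ref{le:exit}(1), the tree is also a tree of $v=b'+\sum_jt_je_j$, and $\sigma(v)\le-\eta$. Our assumption gives $m(v)<\eta^6$. At most $(2/\eta)^4$ parameters $v$ arise in this way, so the long trees have mass at most $16\eta^2\le\eta$.

Next, consider the function
\[
g=\sum_j\min(x_j,s/2)-s
\]
on the trees of $b'$. By Lemma~\ref{le:exit}(2),
\[
\int\min(x_j,s/2)\,d\nu\ge\int_0^{s/2}(M-2y)\,dy=\frac{Ms}2-\frac{s^2}4.
\]
Summing over the four values of $j$, we obtain
\begin{equation}
\label{eq:mean}
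\int g\,d\nu\ge s(M-s)\ge0.
\end{equation}
On the other hand, $g\le1$ everywhere, and $g\le5\eta$ on the trees that are not long. Thus $s(M-s)\le5\eta M+\eta$, which implies $M\le2$. So the positive part of $g$ has integral at most $11\eta$. By~\eqref{eq:mean}, the same bound holds for its negative part.

Call a tree {\em good at $b'$} if it is not long and $g>-\delta$, and {\em bad at $b'$} otherwise. We have shown that
\begin{equation}
\label{eq:bad}
\nu\{\text{trees that are bad at }b'\}\le\eta+\frac{11\eta}\delta\le\frac{12\eta}\delta.
\end{equation}
For a good tree, the nonnegative numbers $\min(x_j,1)-\min(x_j,s/2)$ add up to less than $5\eta+\delta\le2\delta$. Since $s/2+2\delta<1$, it follows that
\begin{equation}
\label{eq:good}
x_1<\frac s2+2\delta\qquad\text{for every tree that is good at }b'.
\end{equation}

We now compare the four choices of $b'$. Let $\mathcal T$ be the family of trees of $b$ with $x_1>3/7+2\delta$. By Lemmas~\ref{le:deficit} and~\ref{le:exit}(2),
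\[
\nu(\mathcal T)\ge1-\frac67-4\delta=\frac1{14}.
\]
Suppose that $T\in\mathcal T$ is good at $b$. Then $g>-\delta$ gives
\[
x_2+x_3+x_4>\frac12-\delta>\frac37,
\]
and so $x_i>1/7$ for some $i\in\{2,3,4\}$. By Lemma~\ref{le:exit}(1), $T$ is a tree of $b+e_i/7$ with the same value of $x_1$. There $s/2=3/7$, so $T$ is bad at $b+e_i/7$ by~\eqref{eq:good}.

Thus every member of $\mathcal T$ is bad at one of the four parameters. By~\eqref{eq:bad},
\[
\frac1{14}\le\frac{48\eta}\delta=0.02688,
\]
which is a contradiction.
\end{proof}

It follows that $F$ is porous in $H$. We pass from porosity to a covering estimate in the standard way.

\begin{corollary}
\label{co:porous}
For every $N\ge4$, there exists $\gamma_N>0$ depending only on $N$ such that $F$ can be covered by $Cr^{-(N-1-\gamma_N)}$ cubes of side $r$ whenever $C\mu<r\le1$.
\end{corollary}

\begin{proof}
Let $u\in F$ and $\eta^{-6}\mu<\ve<\ell$. The parameter $b=u-\ve e_1$ is proper and has deficit $\ve$. Let $v$ be given by Proposition~\ref{pr:four}. Then $\|v-u\|\le2\ve$ and $-7\ve\le\sigma(v)\le-\eta\ve$. By Lemma~\ref{le:exit}(3), $F$ contains no point $w\le v$. The point
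\[
w_0=v+\frac{\sigma(v)}N(1,\dots,1)
\]
lies in $H$, and $\|w_0-u\|\le4\ve$. Every $w$ with $\|w-w_0\|\le\eta\ve/N$ satisfies $w\le v$.

Identify $H$ with $\Rr^{N-1}$ by dropping the last coordinate. We have found a cube of side $2\eta\ve/N^2$ in $\Rr^{N-1}$ that misses $F$ and lies within distance $5\ve$ of $u$.

Fix an odd integer $K\ge16N^2/\eta$. Let $Q\subset\Rr^{N-1}$ be a cube of side $r$ with $16\eta^{-6}\mu<r<\ell$, and divide it into $K^{N-1}$ equal subcubes. If the central subcube contains a point $u\in F$, apply the above with $\ve=r/16$. The resulting cube lies in $Q$ and has side at least $2r/K$, so it contains a subcube. In any case, at least one subcube misses $F$.

Iterating this from scale $\ell/2$ downward gives the claim, with $\gamma_N$ defined by $K^{N-1-\gamma_N}=K^{N-1}-1$.
\end{proof}

\section{Many parameters}
\label{many}

The exponent $\gamma_N$ found above tends to zero as $N\to\infty$. For large $N$, however, a typical tree is affected by only a bounded number of coordinates. This produces many independent obstructions at every scale.

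\begin{proposition}
\label{pr:many}
There exists an absolute constant $\theta\in(0,1)$ with the following property. Let $Q\subset\Rr^N$ be a cube of side $r$ with $2^{N+4}\mu<r<\ell/2$. Then $F$ meets at most $(32\theta)^N$ of the $32^N$ equal subcubes of $Q$.
\end{proposition}

\begin{proof}
Write $Q=b+[0,r]^N$, and label the subcubes by $n\in\{0,\dots,31\}^N$ in the obvious way. We may assume that $Q$ meets $F$. Then $b$ is proper, because its bases have length at least $\ell-2r$. There are two cases.

Suppose first that $\sigma(b)<Nr/4$. A subcube that meets $H$ satisfies $(r/32)\sum_jn_j\le\sigma(b)$, and hence $\sum_jn_j<8N$. The average of this sum over all the subcubes is $15.5N$. By Hoeffding's inequality~\cite{Ho}, the proportion of subcubes meeting $H$ is at most
\[
\exp\bigl(-2N(7.5/31)^2\bigr)\le e^{-N/10}.
\]

Now suppose that $\sigma(b)\ge Nr/4$. By Lemma~\ref{le:deficit}, the trees of $b$ have mass at least $Nr/4$. For such a tree, set
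\[
I(T)=\{j\colon x_j(T)\le r\}.
\]
Let $J$ be any set of at most $N/32$ indices. By Lemma~\ref{le:exit}(2), each of the following three families has mass at most $Nr/16$:
\begin{enumerate}
\item the trees with $\#I(T)>32$, because $\int\#I(T)\,d\nu\le2Nr$;
\item the trees with $x_j\le r/32$ for some $j$;
\item the trees with $I(T)\cap J\ne\emptyset$.
\end{enumerate}
The remaining trees have mass at least $Nr/16$. So there is a set $I$, disjoint from $J$ and with at most $32$ elements, such that the remaining trees with $I(T)=I$ have mass at least $2^{-N}Nr/16>\mu$. By Lemma~\ref{le:exit}(1), they are trees of every $w\in Q$ satisfying $w_j\le b_j+r/32$ for all $j\in I$. Therefore $F$ misses every subcube with $n_j=0$ for all $j\in I$. In particular, $I\ne\emptyset$.

Starting with $J=\emptyset$ and adding each new set $I$ to $J$, we obtain more than $N/1024$ pairwise disjoint sets with this property. Since they involve disjoint sets of coordinates, the proportion of subcubes meeting $F$ is at most $(1-32^{-32})^{N/1024}$.

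Both cases are covered by $\theta=\max\{e^{-1/10},(1-32^{-32})^{1/1024}\}$.
\end{proof}

\begin{theorem}
\label{th:slice}
There exists an absolute constant $\gamma>0$ such that, for every monotone family with $N\ge4$, the set $F(p,\ell,\mu)$ can be covered by
\[
Cr^{-(N-1-\gamma N)}
\]
cubes of side $r$ whenever $C\mu<r\le1$.
\end{theorem}

\begin{proof}
Let $\kappa=-\log\theta/\log32$. Iterating Proposition~\ref{pr:many}, we cover $F$ by $Cr^{-(N-\kappa N)}$ cubes of side $r$ for $C\mu<r\le1$. If $N\ge2/\kappa$, then $N-\kappa N\le N-1-\kappa N/2$. For the finitely many other values of $N$, we use Corollary~\ref{co:porous}. Thus we can take for $\gamma$ the minimum of $\kappa/2$ and the numbers $\gamma_N/N$ with $4\le N<2/\kappa$.
\end{proof}

If almost every orbit of a system is infinite, then $m=0$. Taking $\mu=0$ and letting $\ell\to0$ along a sequence, we obtain the following statement, in which nothing is assumed about the isometries.

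\begin{corollary}
\label{co:slice}
Consider a monotone family with $N\ge4$. For every $p$, the set of proper $u\in H$ for which almost every orbit is infinite has Hausdorff dimension at most $N-1-\gamma N$.
\end{corollary}

\section{Persistency}
\label{persistency}

Corollary~\ref{co:slice} and Fubini's theorem already give a statement about measure. To estimate the dimension when $p$ varies as well, we show that most trees survive a small perturbation.

We say that two systems of order $k$ are {\em $\delta$-close} if their isometries have the same signs, and if their translation parts and the endpoints of their domains differ by at most $\delta$.

\begin{lemma}
\label{le:persist}
Let $S$ and $S'$ be $\delta$-close with $0<\delta\le1$. If almost every orbit of $S'$ is infinite, then $m(S)\le61k\sqrt\delta$.
\end{lemma}

\begin{proof}
Let $L=\delta^{-1/2}$. By~\eqref{eq:transport}, the trees of $S$ with more than $L$ vertices have mass at most $1/L$.

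Which edges are present at a point of $D$ is determined by its position relative to the endpoints of the intervals $D$, $A_i$, $\varphi_i(A_i)$ and $\varphi_i^{\pm1}(D)$. There are at most $10k$ such endpoints, and each of them moves by at most $2\delta$ when $S$ is replaced by $S'$. By~\eqref{eq:transport}, the trees with a vertex within distance $(L+2)\delta$ of one of them have mass at most $20k(L+2)\delta\le60kL\delta$.

Let $T$ be any other tree, and let $x$ be its leftmost point. Every vertex $y\in T$ equals $w(x)$, where $w$ is the word read along the unique simple path from $x$ to $y$. Let $y'$ be the image of $x$ under the same word in the isometries of $S'$. Then $|y'-y|\le L\delta$. So $y'\in D$, and the edges of $S'$ at $y'$ have the same labels and directions as the edges of $S$ at $y$. Since $T$ is a tree, each of these edges either extends the word $w$ or cancels its last letter, and so it leads to another point $z'$ with $z\in T$. Hence the $S'$-orbit of $x$ is finite. By hypothesis, such points $x$ form a null set.

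We conclude that $m(S)\le1/L+60kL\delta\le61k\sqrt\delta$.
\end{proof}

The parameters $(p,u)$ satisfying~\eqref{eq:balance} form a hyperplane of dimension $d+N-1$. Let $\EE$ be the set of proper parameters in this hyperplane for which almost every orbit is infinite.

\begin{theorem}
\label{th:main}
For every monotone family with $N\ge4$, we have
\[
\dim_H\EE\le d+N-1-\frac{\gamma N}2,
\]
where $\gamma$ is the absolute constant in Theorem~\ref{th:slice}.
\end{theorem}

\begin{proof}
It is enough to bound the upper box dimension of the subset $\EE(\ell)\subset\EE$ on which $\min_i|A_i|\ge2\ell$ and $\|p\|,\|u\|\le1/(2\ell)$.

Let $\delta>0$ be small, and choose a $\delta$-net of at most $C\delta^{-d}$ points in $\{\|p\|\le1/(2\ell)\}$. Given $(p',u')\in\EE(\ell)$, take $p$ in the net with $\|p-p'\|\le\delta$. By changing the first coordinate of $u'$ by at most $C\delta$, we get a point $u$ with $\sigma(p,u)=0$. The systems $(p,u)$ and $(p',u')$ are $C\delta$-close. So Lemma~\ref{le:persist} gives $u\in F(p,\ell,\mu)$ with $\mu=C\sqrt\delta$.

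Apply Theorem~\ref{th:slice} with $r$ equal to a sufficiently large constant times $\sqrt\delta$. The intersection of a cube of side $r$ with $H$ can be covered by $C(r/\delta)^{N-1}$ cubes of side $\delta$. Therefore $\EE(\ell)$ can be covered by at most
\[
C\delta^{-d}\,r^{-(N-1-\gamma N)}\Bigl(\frac r\delta\Bigr)^{N-1}\le C\delta^{-(d+N-1-\gamma N/2)}
\]
cubes of side $C\delta$.
\end{proof}

We can now return to the space of all balanced systems.

\begin{corollary}
\label{co:main}
Let $c=\gamma/3$. For every $k\ge3$, we have
\[
\dim_H\EE_k\le(1-c)(3k-3).
\]
In particular, almost every balanced system of order $k$ has a set of finite orbits of positive measure, and the systems of thin type form a null subset of $\BB_k$ of Hausdorff codimension at least $\gamma(k-1)$.
\end{corollary}

\begin{proof}
Fix the signs of the isometries, and write $\varphi_i(x)=\pm x+\tau_i$ and $A_i=[-u_{2i-1},u_{2i}]$. Each endpoint of a base has the form $\pm u_j$ or $\tau_i\pm u_j$. Choose an endpoint that is required to equal $0$, and another one that is required to equal $1$. The finitely many choices account for all of $\BB_k$.

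The two requirements are independent affine equations. They involve only $\tau_1,\dots,\tau_k$ and at most two of the coordinates $u_j$. Set aside two coordinates $u_j$, including those involved. Together with the $\tau_i$, they range over an affine space of dimension $k$, which we parametrize by $p$. The other $2k-2$ coordinates move distinct endpoints outward with unit speed. We get a monotone family with $d=k$ and $N=2k-2\ge4$. Theorem~\ref{th:main} gives the bound $3k-3-\gamma(k-1)$.
\end{proof}

An orientation preserving system is {\em symmetric} if $B_i=1-A_i$ for every $i$; see~\cite{Dy,Sk}. The balanced symmetric systems of order $k$ form a set of dimension $2k-2$.

\begin{corollary}
\label{co:sym}
For every $k\ge5$, the symmetric systems of thin type of order $k$ form a set of Hausdorff dimension at most $(1-\gamma/4)(2k-2)$.
\end{corollary}

\begin{proof}
Write $A_i=[p_i-u_i/2,\,p_i+u_i/2]$, so that $\varphi_i(x)=x+1-2p_i$. The points $0$ and $1$ are endpoints of bases exactly when $u_i=2p_i$ or $u_i=2-2p_i$ for some $i$. Each of these conditions leaves a monotone family with $d=k$ and $N=k-1\ge4$, and Theorem~\ref{th:main} applies.
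\end{proof}

\section{Concluding remarks}
\label{conclu}

Theorem~\ref{th:main} says nothing about families in which fewer than four coordinates can be varied with the isometries fixed. These include the family that leads to the Rauzy gasket, and the symmetric systems of orders three and four. It also does not distinguish thin systems from the other members of $\EE_k$. For this reason, it does not decide how frequent infinite type is among interval translation maps, almost all of which belong to $\EE_k$.

The number four enters through~\eqref{eq:mean}, which has no analogue with three summands. By Proposition~\ref{pr:itm}, the conclusion of Theorem~\ref{th:main} is false for $N=2$. We do not know what happens for $N=3$.

We have made no attempt to optimize the constants, and the value of $c$ given by the proof is extremely small. Still, Proposition~\ref{pr:itm} and Corollary~\ref{co:main} place the codimension of $\EE_k$ in $\BB_k$ between $\gamma(k-1)$ and $k-2$, so its order of growth is determined. It is natural to ask whether interval translation maps account for the leading term.

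\begin{question}
Is it true that $\dim_H\EE_k=2k+o(k)$ as $k\to\infty$?
\end{question}

\end{document}
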